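\documentclass[a4paper,leqno,10pt]{amsbook}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\renewcommand{\thesection}{\thechapter.\arabic{section}}
\numberwithin{equation}{chapter}
\swapnumbers
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Qa}{\overline{\mathbb Q}}
\newcommand{\Ka}{\overline K}
\newcommand{\df}{\mathfrak d}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}

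\title{Uniform height inequalities over arithmetic function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the height inequalities of Szpiro, Parshin and Vojta for transcendental objects over arithmetic function fields, with constants independent of the degree of the field of definition. The height of a hyperbolic pointed curve which cannot be defined over a number field is bounded linearly by its conductor and the logarithmic root discriminant. The uniform $abc$ inequality holds for every transcendental element, with a logarithmic error term. The proofs rely on a lemma on the logarithmic derivative over an adelic curve, which is uniform in the algebraic covering.
\end{abstract}
\maketitle

\chapter*{Introduction}

Several central conjectures of Diophantine geometry bound a height by a measure of ramification. Among them are the $abc$ conjecture, Szpiro's inequality, the arithmetic canonical class inequality proposed by Parshin, and Vojta's inequality for algebraic points on curves (see \cite{MB,VojCIME}). In their strongest form, the field of definition varies freely and intervenes only through its root discriminant. This uniformity is a deep requirement: by Granville and Stark \cite{GS}, the uniform $abc$ conjecture excludes Siegel zeros of odd quadratic characters. Proofs of Vojta's conjecture for points of \emph{bounded} degree over number fields were announced in December 2026 (see \cite{OAI}). To our knowledge the uniform conjectures remain open, and we make no use of these announcements.

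Over a complex function field, the uniform statements are theorems. The $abc$ inequality is due to Stothers and Mason \cite{Mas}. Height inequalities on curves were obtained by Szpiro \cite{Szp}, Esnault and Viehweg \cite{EV} and Vojta \cite{Voj91}, and with the optimal coefficient by Yamanoi \cite{Yam} and McQuillan \cite{McQ13}. However, the geometric height ignores the prime numbers and the Archimedean places, and it does not have the Northcott property.

Moriwaki \cite{Mor00} introduced heights over finitely generated extensions of $\Q$, called arithmetic function fields, which take all these places into account and do have the Northcott property. Chen and Moriwaki \cite[Chapter 2]{CM} constructed such heights by means of explicit proper adelic curves. Roth's theorem has been extended to arithmetic function fields by Vojta \cite{VojRoth}. In this article, we consider the uniform conjectures for these heights.

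Let $K=\Q(T_1,\ldots,T_n)$ with $n\geqslant1$, and let $S$ be the proper adelic curve attached to $K$ and to a parameter $\lambda>0$ in \cite[Theorem A]{CM}. Every arithmetic function field of transcendence degree $n$ is a finite extension $L$ of $K$. Each non-Archimedean place $w$ of $L$ has a weight $\ell(w)$, which is the analogue of $\ln(\mathrm N\mathfrak p)/[F:\Q]$ for a prime of a number field $F$. These weights define the logarithmic root discriminant $d(L)$ (see \S\ref{sec:disc}). The conductor $\cond_L(X,\boldsymbol x)$ of a pointed curve over $L$ is the sum of the weights of its places of bad reduction. Let $h_\kappa$ be a height function on $\overline M_{g,r}$ associated with the ample class $\kappa$, which is the self-intersection along the fibres of the logarithmic dualizing sheaf. Our main result is the following (see \S\ref{sec:moduli}).

\begin{theoA}
Let $g$ and $r$ be non-negative integers such that $\chi=2g-2+r>0$, and let $\varepsilon>0$. There exists a constant $C$ with the following property. For any finite extension $L/K$ and any smooth projective $r$-pointed curve $(X,\boldsymbol x)$ of genus $g$ over $L$ whose moduli point does not belong to $M_{g,r}(\Qa)$, one has
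\[h_\kappa(X,\boldsymbol x)\leqslant(2\chi^2+\varepsilon)\big(\cond_L(X,\boldsymbol x)+d(L)\big)+C.\]
\end{theoA}

The constant depends neither on the curve nor on $L$. For $r=0$ this is an inequality of Parshin's type, and hence a linear form of the Shafarevich conjecture. For $(g,r)=(1,1)$ it is an inequality of Szpiro's type. For $g\geqslant2$ and $r=1$ it is a linear form of Mordell's conjecture, which bounds the curve and the point simultaneously.

On a fixed curve we obtain better coefficients. We denote by $N^{(1)}_{D,L}$ the truncated counting function of a divisor $D$, and by $\rad_L(u)$ the sum of the weights of the places at which $u(1-u)$ or $u$ is not a unit (see \S\ref{sec:abc} and \S\ref{sec:curve}).

\begin{theoB}
In the following statements, the constants $C$ do not depend on the finite extension $L/K$ or on the point under consideration.
\begin{enumerate}[label=\rm(\arabic*)]
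\item For any $u\in L\setminus\Qa$, if we set $R=\rad_L(u)+d(L)$, then
\[h(u)\leqslant R+4\ln(2+R)+C.\]
\item Let $X$ be a smooth, projective and geometrically connected curve over a finite extension $K_1$ of $K$, and $D$ be a reduced divisor on $X$ such that $\chi=\deg(K_X+D)>0$. For $\varepsilon>0$, $L\supseteq K_1$ and $P\in(X\setminus D)(L)$, the inequality
\[h_{K_X+D}(P)\leqslant(c+\varepsilon)\big(N^{(1)}_{D,L}(P)+d(L)\big)+C\]
holds in the following cases.
\begin{enumerate}[label=\rm(2.\alph*)]
\item If $(X,D)$ is the base change of a pair $(X_0,D_0)$ over a number field, it holds with $c=1$ for any $P\notin X_0(\Qa)$.
\item If $(X,D)_{\Ka}$ cannot be defined over $\Qa$, it holds with $c=\max\{2,\chi\}$ for any $P$. Moreover, there exist an index $i$ and a non-constant rational function $\varphi$ on $X_{\Ka}$ such that it holds with $c=2$ whenever $\varphi(P)$ is transcendental over $\Q((T_j)_{j\neq i})$.
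\end{enumerate}
\end{enumerate}
\end{theoB}

These results fall short of the full conjectures in two respects. They say nothing about objects defined over $\Qa$, for which the statements are the uniform conjectures over number fields. Moreover, we do not reach the optimal coefficients of the geometric case, such as $c=1$ in (2.b).

The geometric ideas in the proofs are classical. The identity used for $abc$ is that of Stothers and Mason. Theorem \ref{thm:taut} is an arithmetic version of McQuillan's tautological inequality \cite{McQ98}, whose analogue over number fields is discussed in \cite{VojCIME}. Lemma \ref{lem:slope} follows the method of \cite{EV}, and the use of a foliation in (2.b) follows \cite{Voj91}. What has to be added is the control of a derivation at the places which do not exist in the geometric case. Above a prime number, the residue fields are imperfect and the ramification may be wild. At the Archimedean places, one has to bound a logarithmic derivative on the torus $|T_j|=1$ itself, with no exceptional set of radii, on a covering with arbitrarily many sheets. For this we combine the area method of Ahlfors with Jensen's formula, and we use the positivity of $\lambda$ to bound degrees by heights.

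The article has three chapters. The first recalls the adelic curve $S$ and introduces discriminants and counting functions. The second contains the estimates of logarithmic derivatives, the $abc$ inequality and the tautological inequality. In the third, we convert positivity on complex curves into height inequalities and complete the proofs of both theorems.

\chapter{Reminder and preliminaries}

Throughout the article, we fix an integer $n\geqslant1$, a real number $\lambda>0$, the field $K=\Q(T_1,\ldots,T_n)$ and an algebraic closure $\Ka$. The letter $L$ denotes a finite extension of $K$ in $\Ka$. The letter $C$ denotes a constant which may change from line to line. It never depends on $L$ or on the point under consideration, and the same holds for the terms $O(1)$.

\section{The adelic curve}

We recall the construction of \cite[\S2.7]{CM}. The measure space $(\Omega,\mathcal A,\nu)$ of $S$ is the disjoint union of the following parts.
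\begin{enumerate}[label=\rm(\arabic*)]
\item The set $\Omega_\infty$ of points $z$ of the torus $\{|z_1|=\cdots=|z_n|=1\}$ with algebraically independent coordinates. It carries the Haar probability measure, and $|a|_z=|a(z)|$.
\item The prime numbers $p$. Each has mass $1$ and carries the Gauss extension of the $p$-adic absolute value.
\item The non-constant irreducible polynomials $F\in\Z[T_1,\ldots,T_n]$, up to sign. One has $|a|_F=\mathrm e^{-\ord_F(a)}$. The mass of $F$ is $m(F)+\lambda\deg(F)$, where $m(F)\geqslant0$ is the logarithmic Mahler measure.
\item A point $\infty$ of mass $\lambda$, with $|a|_\infty=\mathrm e^{\deg(a)}$.
\end{enumerate}
We denote by $\Omega_\fin$ the union of the last three parts. Its elements are discrete absolute values, and an element of $K^\times$ is a unit at all but finitely many of them. The adelic curve $S$ is proper, namely it satisfies the product formula.

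Let $(\Omega_L,\mathcal A_L,\nu_L)$ be the measure space of the algebraic covering $S\otimes_KL$ (see \cite[\S2.2]{CM}), which is also proper. The fibre over $\omega\in\Omega$ consists of the extensions $w$ of $\omega$, with the probabilities $[L_w:K_\omega]/[L:K]$. We define $\Omega_{L,\infty}$ and $\Omega_{L,\fin}$ as the inverse images of $\Omega_\infty$ and $\Omega_\fin$.

\section{Heights}

For $(a_0:\cdots:a_m)\in\PP^m(L)$ and $a\in L$, we set
\[h(a_0:\cdots:a_m)=\int_{\Omega_L}\ln\max_j|a_j|_w\,\nu_L(\mathrm dw),\qquad h(a)=h(1:a).\]
These numbers do not depend on $L$. By the product formula, $h(1/a)=h(a)$ for $a\neq0$, so that
\begin{equation}\label{eq:L1}
\int_{\Omega_L}\big|\ln|a|_w\big|\,\nu_L(\mathrm dw)=2h(a).
\end{equation}

Weil's height machine holds over any proper adelic curve (see \cite[Chapter 6]{CMbook}). A $\Q$-line bundle $N$ on a projective $\Ka$-variety $Y$ determines a function $h_N$ on $Y(\Ka)$, up to a bounded function. This construction is additive in $N$ and compatible with pull-backs. If a positive multiple of $N$ has a section $s$, then $h_N$ is bounded from below outside the zero locus of $s$. When $A$ is ample, we choose $h_A$ to be non-negative.

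\section{Discriminants and counting functions}\label{sec:disc}

For $w\in\Omega_{L,\fin}$, let $\OO_w\subset L$ be the valuation ring, $\varpi_w$ be a uniformizer, and $\df_w$ be a generator of the different of $L/K$ at $w$.

\begin{defi}
The \emph{weight} of $w$ and the \emph{logarithmic root discriminant} of $L$ are the non-negative numbers
\[\ell(w)=-\nu_L(\{w\})\ln|\varpi_w|_w,\qquad d(L)=-\sum_{w\in\Omega_{L,\fin}}\nu_L(\{w\})\ln|\df_w|_w.\]
\end{defi}

The sum has finitely many non-zero terms. Note that $\sum_{w|\omega}\ell(w)\leqslant\ell(\omega)$. Hence the places above a fixed finite subset of $\Omega_\fin$ have total weight $O(1)$.

\begin{defi}\label{def:N1}
Let $Y$ be a projective scheme over a finite extension $K_1$ of $K$, and $D$ be an effective divisor on $Y$. Choose a projective model $(\mathscr Y,\mathscr D)$ over a finitely generated subring $R_1$ of $K_1$. A place $w\in\Omega_{L,\fin}$, where $L\supseteq K_1$, is called \emph{good} if $R_1\subset\OO_w$. For $P\in(Y\setminus D)(L)$, we say that $P$ \emph{avoids} $D$ at $w$ if $w$ is good and $P\in(\mathscr Y\setminus\mathscr D)(\OO_w)$. The \emph{truncated counting function} $N^{(1)}_{D,L}(P)$ is the sum of the weights of the places at which $P$ does not avoid $D$.
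\end{defi}

The places which are not good lie above a fixed finite subset of $\Omega_\fin$, and two models become isomorphic after enlarging $R_1$. Therefore $N^{(1)}_{D,L}(P)$ is independent of the model up to $O(1)$.

\begin{lemm}\label{lem:CW}
Let $L'/L$ be an extension of degree at most $N$, and $\Sigma$ be a finite subset of $\Omega_{L,\fin}$ outside which the different of $L'/L$ is trivial. Let $\Sigma'$ be the set of places of $L'$ above $\Sigma$. Then
\[d(L')+\sum_{w'\in\Sigma'}\ell(w')\leqslant d(L)+\sum_{w\in\Sigma}\ell(w)+\ln(N!).\]
\end{lemm}

\begin{proof}
Let $w'$ lie above $w$, let $m=[L'_{w'}:L_w]$, and let $\df$ generate the different of $L'_{w'}/L_w$. The element $(m\varpi_w)^{-1}$ has trace $\varpi_w^{-1}$, which is not integral. Hence $|m\varpi_w|_w<|\df|_{w'}$. Since the valuation is discrete, we obtain
\[|\varpi_{w'}\df|_{w'}\geqslant|m\varpi_w|_w\geqslant|N!\,\varpi_w|_w.\]
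We take logarithms and sum over $\Sigma'$ with respect to $\nu_{L'}$. The assertion then follows from the transitivity of the different and the equality $\int_{\Omega_{\fin}}\ln|N!|_\omega\,\nu(\mathrm d\omega)=-\ln(N!)$.
\end{proof}

\chapter{Logarithmic derivatives}

In this chapter, we fix an index $i\in\{1,\ldots,n\}$ and we let $K'=\Q((T_j)_{j\neq i})$. We denote by $\partial=\partial_i$ the unique extension of $T_i\,\partial/\partial T_i$ to a derivation of $\Ka$. Its kernel is the algebraic closure of $K'$. An element of $\Ka$ annihilated by all of $\partial_1,\ldots,\partial_n$ belongs to $\Qa$.

\section{Non-Archimedean places}

The derivation $\partial$ preserves $\Z[T_1,\ldots,T_n]$ and does not increase degrees. It therefore preserves the valuation ring of every $\omega\in\Omega_\fin$. The proof of the next statement requires no assumption on the residue fields.

\begin{prop}\label{prop:fin}
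Let $w\in\Omega_{L,\fin}$ and $u\in L^\times$. Then
\[|\partial u/u|_w\leqslant|\varpi_w\df_w|_w^{-1}.\]
If $|u|_w=1$, then $|\partial u/u|_w\leqslant|\df_w|_w^{-1}$.
\end{prop}

\begin{proof}
Let $A$ be the valuation ring of $K$ below $w$, and $B$ be its integral closure in $L$, which is a free $A$-module. We fix a basis of $B$ and denote by $M_a$ the matrix of multiplication by $a\in L$. In coordinates, $\partial$ acts on $L$ as $x\mapsto\partial x+\Gamma x$, for a matrix $\Gamma$ with entries in $K$. The Leibniz rule gives
\[M_{\partial a}=\partial M_a+\Gamma M_a-M_a\Gamma.\]
Let $a$ and $b$ be elements of $B$. Since $M_a$ and $M_b$ commute, one has
\[\Tr_{L/K}(b\,\partial a)=\Tr(M_b\,\partial M_a)\in A.\]
Thus $\partial(B)$ is contained in the inverse different. By the quotient rule, $|\partial a|_w\leqslant|\df_w|_w^{-1}$ for any $a\in\OO_w$, which proves the second assertion. For the first, write $u=\varpi_w^kv$ with $v$ a unit, so that $\partial u/u=k\,\partial\varpi_w/\varpi_w+\partial v/v$.
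\end{proof}

\section{Archimedean places}

In this section, we set $q=[L:K]$. For $a\in L^\times$, we write the characteristic polynomial of $a$ as
\[\mathrm N_{L/K}(Y-a)=c_q^{-1}\,\Pi_a,\qquad \Pi_a=\sum_{j=0}^qc_jY^j,\]
where $c_0,\ldots,c_q\in\Q[T_1,\ldots,T_n]$ have no common factor. We define
\[\delta(a)=\frac1q\max_j\deg(c_j).\]
Reversing the order of the coefficients shows that $\delta(1/a)=\delta(a)$.

\begin{lemm}\label{lem:delta}
One has $\lambda\,\delta(a)\leqslant h(a)$.
\end{lemm}

\begin{proof}
For $\omega\in\Omega_\fin$, Gauss's lemma shows that the mean of $\ln^+|a|_w$ over the fibre of $\omega$ is $q^{-1}\ln\max_j|c_j/c_q|_\omega$. This equals $q^{-1}\ord_F(c_q)$ if $\omega=F$, and $\delta(a)-q^{-1}\deg(c_q)$ if $\omega=\infty$. The masses of these places are at least $\lambda\deg(F)$ and $\lambda$ respectively, and $\sum_F\deg(F)\ord_F(c_q)=\deg(c_q)$. The other places contribute non-negatively to $h(a)$.
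\end{proof}

\begin{theo}\label{thm:LLD}
There exists a constant $C$, depending only on $\lambda$, such that, for any $L$ and any $u\in L^\times$,
\[\int_{\Omega_{L,\infty}}\ln^+|\partial u/u|_w\,\nu_L(\mathrm dw)\leqslant2\ln\big(2+h(u)+d(L)\big)+C.\]
\end{theo}

\begin{proof}
We may assume that $i=1$ and that $v=\partial u/u$ is non-zero. Let $I$ be the integral to be estimated.

\textbf{Step 1.} Fix algebraically independent numbers $z'=(z_2,\ldots,z_n)$ of modulus $1$. They define an embedding $K\to\C(T_1)$. The algebra $L\otimes_K\C(T_1)$ is the ring of meromorphic functions of a compact Riemann surface $\Gamma$, which may be disconnected, and $T_1$ defines a map $\tau:\Gamma\to\PP^1(\C)$ of degree $q$. For a function $f$ on $\Gamma$ and $s\in\mathbb R$, we set
\[M_s(f)=\frac1{2\pi q}\int_0^{2\pi}\ \sum_{\tau(x)=\exp(s+\sqrt{-1}\theta)}f(x)\dd\theta.\]
This is the integral of $f$ with respect to a probability measure. If $z_1$ is transcendental over $\Q(z')$, the points of $\tau^{-1}(z_1)$ correspond to the embeddings $L\to\C$ above $(z_1,z')$. Hence the integral over $\Omega_{L,\infty}$ is obtained by averaging $M_0$ over $z'$.

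Let $a\in L^\times$. For all but finitely many $y\in\C$, the function
\begin{equation}\label{eq:norm}
t\longmapsto\prod_{\tau(x)=t}(y-a(x))=\frac{\Pi_a(t,z',y)}{c_q(t,z')}
\end{equation}
is a quotient of two non-zero polynomials of degree at most $q\delta(a)$. By Jensen's formula, the mean of the logarithm of the modulus of such a polynomial on the circle $|t|=\mathrm e^s$ is a piecewise affine function of $s$, with slopes in $[0,q\delta(a)]$. Therefore $s\mapsto M_s(\ln|y-a|)$ is $\delta(a)$-Lipschitz. Averaging over $|y|=1$, we obtain
\begin{equation}\label{eq:lip}
\big|M_s(\ln^+|a|)-M_0(\ln^+|a|)\big|\leqslant\delta(a)\,|s|.
\end{equation}

\textbf{Step 2.} For all but finitely many $y$, no solution of $u(x)=y$ lies in a fibre of $\tau$ containing a pole of $u$. By \eqref{eq:norm}, there are then at most $q\delta(u)$ solutions in $\tau^{-1}(\C)$. The measure with density $|y|^{-2}(1+\ln^2|y|)^{-1}$ on $\C$ has total mass $2\pi^2$. In the local coordinate $\ln\tau=s+\sqrt{-1}\theta$, the derivative of $u$ is $\partial u$, so the pull-back of this measure by $u$ is $\psi\dd s\dd\theta$, where
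\[\psi=\frac{|v|^2}{1+\ln^2|u|}.\]
Consequently $\int_{\mathbb R}M_s(\psi)\dd s\leqslant\pi\delta(u)$. Let $\Delta=1+\delta(u)+\delta(v)$. There exists $s\in[0,1/\Delta]$ such that $M_s(\psi)\leqslant\pi\Delta^2$.

One has $\ln^+|v|\leqslant\frac12\ln(1+\psi)+\ln(1+|\ln|u||)$. By the concavity of the logarithm,
\[M_s(\ln^+|v|)\leqslant\tfrac12\ln(1+\pi\Delta^2)+\ln\big(1+M_s(|\ln|u||)\big).\]
We apply \eqref{eq:lip} to $v$, $u$ and $1/u$, and we obtain
\[M_0(\ln^+|v|)\leqslant2+\ln\Delta+\ln\big(3+M_0(|\ln|u||)\big).\]
Since $\Delta$ does not depend on $z'$, averaging over $z'$ and using concavity, \eqref{eq:L1} and Lemma \ref{lem:delta} gives
\begin{equation}\label{eq:I}
I\leqslant2+\ln\Big(1+\frac{h(u)+h(v)}\lambda\Big)+\ln\big(3+2h(u)\big).
\end{equation}

\textbf{Step 3.} By \eqref{eq:L1}, the places of $\Omega_{L,\fin}$ at which $u$ is not a unit have total weight at most $2h(u)$. Proposition \ref{prop:fin} then yields $h(v)\leqslant I+d(L)+2h(u)$. Let $H=2+h(u)+d(L)$. The inequality \eqref{eq:I} becomes
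\[I\leqslant\ln(H+I)+\ln H+C\leqslant2\ln H+I/H+C.\]
As $I$ is finite and $H\geqslant2$, we deduce that $I\leqslant4\ln H+2C$. Hence $I/H$ is bounded, and the theorem follows.
\end{proof}

\section{The $abc$ inequality}\label{sec:abc}

\begin{proof}[Proof of Theorem B (1)]
Since $u\notin\Qa$, we can choose $i$ such that $\partial u\neq0$. Let $u'=1-u$, $v=\partial u/u$ and $v'=\partial u'/u'$. Then $(v:v')=(u':-u)$ in $\PP^1(L)$. Since $u+u'=1$, one has
\[h(u)\leqslant h(u':u)+\ln2=\int_{\Omega_L}\ln\max\{|v|_w,|v'|_w\}\,\nu_L(\mathrm dw)+\ln2.\]
By Proposition \ref{prop:fin}, the integral over $\Omega_{L,\fin}$ is at most $R$. We apply Theorem \ref{thm:LLD} to $u$ and $u'$, noting that $h(u')\leqslant h(u)+\ln2$, and we obtain
\[h(u)\leqslant R+4\ln(2+h(u)+R)+C.\]
This first implies $h(u)\leqslant2R+C$. Substituting this bound in the logarithm gives the assertion.
\end{proof}

\section{The tautological inequality}

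In this section, we fix a smooth projective scheme $Y$ over a finite extension $K_1$ of $K$, a simple normal crossing divisor $D$ and an ample line bundle $A$ on $Y$. We also fix a vector bundle $E$ on $Y$ and a homomorphism
\[E\longrightarrow\Omega^1_{Y/K'}(\log D).\]
Note that the differentials are taken over $K'$, and not over $K_1$.

For $L\supseteq K_1$ and $P\in(Y\setminus D)(L)$, the rule $\mathrm df\mapsto\partial(f(P))$ defines a linear form on $P^*\Omega^1_{Y/K'}$, and hence a linear form $\theta_P:P^*E\to L$. If $\theta_P\neq0$, it determines a point $P'$ above $P$ in the bundle $\PP(E)$ of rank one quotients of $E$.

\begin{theo}\label{thm:taut}
There exists a constant $C$ such that, for any $L\supseteq K_1$ and any $P\in(Y\setminus D)(L)$ with $\theta_P\neq0$,
\[h_{\OO_E(1)}(P')\leqslant N^{(1)}_{D,L}(P)+d(L)+C\ln\big(2+h_A(P)+d(L)\big).\]
\end{theo}

\begin{proof}
\textbf{Step 1.} Locally on $Y$, the sheaf $\Omega^1_{Y/K'}(\log D)$ is generated by forms $\mathrm df/f$, where $f$ is a unit or an equation of a component of $D$. After replacing $A$ by a power, we can therefore choose the following finite data:
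\begin{enumerate}[label=\rm(\alph*)]
\item sections $\sigma_k$ which generate $E\otimes A$;
\item sections $s_\alpha$ of $A$ without common zero, and the affine open sets $U_\alpha=\{s_\alpha\neq0\}$;
\item regular functions $c_{\alpha kj}$ and $f_{\alpha j}$ on $U_\alpha$, with $f_{\alpha j}$ invertible on $U_\alpha\setminus D$, such that the image of $\sigma_k/s_\alpha$ is $\sum_jc_{\alpha kj}\,\mathrm df_{\alpha j}/f_{\alpha j}$.
\end{enumerate}
We enlarge the ring $R_1$ of Definition \ref{def:N1} so that these data extend to the model with the same properties.

For each $w\in\Omega_L$, let $\alpha(w)$ be the first index for which $|s_\alpha(P)|_w$ is maximal, in any trivialization of $P^*A$. The sections $\sigma_k$ generate $\OO_E(1)\otimes A$, and the sections $s_\alpha$ generate $A$. Subtracting the corresponding heights gives
\begin{equation}\label{eq:hO1}
h_{\OO_E(1)}(P')=\int_{\Omega_L}\ln\max_k\big|\theta_P(\sigma_k/s_{\alpha(w)})\big|_w\,\nu_L(\mathrm dw)+O(1).
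\end{equation}
If $P\in U_\alpha$, we set $u_{\alpha j}=f_{\alpha j}(P)\in L^\times$, so that
\begin{equation}\label{eq:theta}
\theta_P(\sigma_k/s_\alpha)=\sum_jc_{\alpha kj}(P)\,\frac{\partial u_{\alpha j}}{u_{\alpha j}}.
\end{equation}

\textbf{Step 2.} The sections $s_\alpha$ define a finite morphism to a projective space. Hence every regular function on $U_\alpha$ is integral over the $K_1$-algebra generated by the $s_\beta/s_\alpha$. Fixing integral equations, we draw two consequences. First, for $P\in U_\alpha$,
\begin{equation}\label{eq:hu}
h(u_{\alpha j})\leqslant C(1+h_A(P)).
\end{equation}
Second, there is a non-negative integrable function $\gamma$ on $\Omega_{K_1}$, independent of $L$ and $P$, such that $\ln|c_{\alpha(w)kj}(P)|_w\leqslant\gamma(w|_{K_1})$ for all $w$, $k$ and $j$. Since $\nu(\Omega_\infty)=1$, the formulas \eqref{eq:hO1} and \eqref{eq:theta} lead to
\[h_{\OO_E(1)}(P')\leqslant\int_{\Omega_L}\max_j\ln^+\big|\partial u_{\alpha(w)j}/u_{\alpha(w)j}\big|_w\,\nu_L(\mathrm dw)+C.\]

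\textbf{Step 3.} If $P$ avoids $D$ at $w\in\Omega_{L,\fin}$, then $P$ is an $\OO_w$-point of the model of $U_{\alpha(w)}\setminus D$, and all the $u_{\alpha(w)j}$ are units at $w$. By Proposition \ref{prop:fin}, the integral over $\Omega_{L,\fin}$ is thus at most $N^{(1)}_{D,L}(P)+d(L)$. On $\Omega_{L,\infty}$, we bound the integrand by the sum of $\ln^+|\partial u_{\alpha j}/u_{\alpha j}|_w$ over all $j$ and all $\alpha$ such that $P\in U_\alpha$. Theorem \ref{thm:LLD} and \eqref{eq:hu} complete the proof.
\end{proof}

\chapter{Global height inequalities}

\section{From complex curves to heights}

We begin with a standard consequence of the duality theorem of Boucksom, Demailly, P\u aun and Peternell \cite{BDPP}. That theorem states that a $\Q$-line bundle on a smooth complex projective variety is pseudo-effective if its degree is non-negative on the general member of every covering family of curves. The same mechanism underlies the work of Ben Yaacov and Hrushovski \cite{BH}.

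\begin{lemm}\label{lem:BDPP}
Let $Z$ be a projective scheme over $\Q$, $V$ be an open subset, $A$ be an ample line bundle and $N$ be a $\Q$-line bundle on $Z$.
\begin{enumerate}[label=\rm(\arabic*)]
\item If $N$ has non-negative degree on every integral curve of $Z_\C$ meeting $V$, then, for any $\varepsilon>0$, one has $h_N\geqslant-\varepsilon h_A-C$ on $V(\Ka)$.
\item If $N$ is big on every subvariety of $Z_{\Qa}$ meeting $V$, then there is $c>0$ such that $h_N\geqslant c\,h_A-C$ on $V(\Ka)$.
\end{enumerate}
\end{lemm}

\begin{proof}
We may assume that $\varepsilon$ is rational. We prove both inequalities on $W\cap V$, for every subvariety $W$ of $Z_{\Qa}$ meeting $V$, by induction on $\dim W$. In case (1), the pull-back of $N$ to a resolution of $W$ is pseudo-effective, so $N+\varepsilon A$ is big on $W$. In case (2), $N-cA$ is big on $W$ for some rational $c>0$. The height attached to a big class is bounded from below outside a proper closed subset defined over $\Qa$. We apply the induction hypothesis to the finitely many components of this subset which meet $V$.
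\end{proof}

\begin{theo}\label{thm:general}
Let $Y$ be a smooth projective scheme over $\Q$, $D$ be a simple normal crossing divisor, and $U=Y\setminus D$. Let $N$ be a $\Q$-line bundle which is big on every subvariety meeting $U$. Assume that, for any morphism $j:B\to Y_\C$ from a smooth connected projective curve whose image meets $U$, every invertible quotient of $j^*\Omega^1_{Y/\Q}(\log D)$ has degree at least $\deg(j^*N)$. Then, for any $\varepsilon>0$, there exists $C$ such that
\[h_N(P)\leqslant(1+\varepsilon)\big(N^{(1)}_{D,L}(P)+d(L)\big)+C\]
for any $L$ and any $P\in U(L)\setminus U(\Qa)$.
\end{theo}

\begin{proof}
Let $E=\Omega^1_{Y/\Q}(\log D)$. Choose an ample line bundle $A$ on $Y$ such that $\OO_E(1)\otimes A$ is ample. Since some coordinate of $P$ is transcendental, there is an index $i$ for which the form $\theta_P$, attached to the natural map $E_K\to\Omega^1_{Y_K/K'}(\log D)$, is non-zero. Let $P'\in\PP(E)(L)$ be the corresponding point, and let $\eta>0$.

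By hypothesis, $\OO_E(1)-N$ has non-negative degree on the curves of $\PP(E)_\C$ which meet the inverse image of $U$. Lemma \ref{lem:BDPP} (1) gives
\[h_N(P)\leqslant(1+\eta)\,h_{\OO_E(1)}(P')+\eta\,h_A(P)+C.\]
Let $R=N^{(1)}_{D,L}(P)+d(L)$. We apply Theorem \ref{thm:taut} and bound the logarithmic term by $\eta(h_A(P)+R)+C$, which yields
\[h_N(P)\leqslant(1+\eta)^2R+\eta(2+\eta)\,h_A(P)+C.\]
By Lemma \ref{lem:BDPP} (2), one has $c\,h_A(P)\leqslant h_N(P)+C$, where $c>0$ is independent of $\eta$. It suffices to take $\eta$ small.
\end{proof}

\section{Moduli of pointed curves}\label{sec:moduli}

In this section, we fix $g$ and $r$ such that $\chi=2g-2+r>0$. For a stable $r$-pointed curve $f:\mathscr X\to B$ of genus $g$, let $\omega$ be the relative dualizing sheaf, $\Sigma$ be the sum of the marked sections, and $\Lambda=\omega(\Sigma)$. We use three classical facts.
\begin{enumerate}[label=\rm(\roman*)]
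\item If $B$ is projective, then $\Lambda$ is nef. The class $\kappa=f_*(c_1(\Lambda)^2)$ is ample on $\overline M_{g,r}$ (see \cite{Cor} and \cite[Chapter XIV]{ACG}).
\item The formation of the vector bundle $f_*(\omega\otimes\Lambda)$ commutes with base change. On the stack $\overline{\mathcal M}_{g,r}$, it is the sheaf of differential forms with logarithmic poles along the boundary (see \cite[Chapter XIII]{ACG}).
\item There is a smooth projective $\Q$-scheme $Y$ with a morphism to $\overline{\mathcal M}_{g,r}$, such that the inverse image $U$ of $\mathcal M_{g,r}$ is finite \'etale and surjective over $\mathcal M_{g,r}$, and $D=Y\setminus U$ is a simple normal crossing divisor.
\end{enumerate}
For (iii), one takes $Y=\overline M_{0,r}$ if $g=0$. Otherwise, one starts from the compactified moduli scheme with level $3$ structure, which carries a stable curve \cite{Del}, adds the marked points, and resolves the singularities outside $U$.

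\begin{lemm}\label{lem:slope}
Let $f:\mathscr X\to B$ be a stable $r$-pointed curve of genus $g$ over a smooth connected complex projective curve, with smooth generic fibre. If a line bundle $Q$ on $B$ receives a non-zero homomorphism from $f_*(\omega\otimes\Lambda)$, then
\[\deg(Q)\geqslant\frac{(\Lambda^2)}{2\chi^2}.\]
\end{lemm}

\begin{proof}
We replace $\mathscr X$ by its minimal resolution. Since the singularities are rational double points, this changes neither $(\Lambda^2)$ nor the direct image. Let $F$ be a fibre. Choose rational numbers $t<(\Lambda^2)/(2\chi)$ and $0<c<1/\chi$. The class $\Lambda-tF$ has positive self-intersection and positive degree on $F$, so it is big by the Riemann--Roch theorem. Let $\Delta$ be an effective $\Q$-divisor in this class. The restriction of $c\Delta$ to a general fibre has degree $c\chi<1$. Hence the multiplier ideal $\mathcal J=\mathcal J(c\Delta)$ is trivial along the generic fibre, and
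\[V=f_*(\omega\otimes\Lambda\otimes\mathcal J)\]
is a subsheaf of $f_*(\omega\otimes\Lambda)$ of the same rank.

Suppose that $\deg(Q)<ct$. Then the class
\[\Lambda-f^*Q-c\Delta\equiv(1-c)\Lambda+(ct-\deg(Q))F\]
is nef and big. Nadel's vanishing theorem \cite[Theorem 9.4.8]{Laz} gives
\[H^1(\mathscr X,K_{\mathscr X}\otimes\Lambda\otimes f^*Q^{-1}\otimes\mathcal J)=0.\]
By the Leray spectral sequence, $H^1(B,K_B\otimes V\otimes Q^{-1})=0$. By Serre duality, $\operatorname{Hom}(V,Q)=0$, which contradicts the hypothesis. Therefore $\deg(Q)\geqslant ct$, and we pass to the limit in $c$ and $t$.
\end{proof}

We say that a smooth pointed curve over $L$ has \emph{good reduction} at $w\in\Omega_{L,\fin}$ if it extends to an object of $\mathcal M_{g,r}(\OO_w)$. Its conductor is the sum of $\ell(w)$ over the remaining places.

\begin{proof}[Proof of Theorem A]
Let $(Y,D)$ be as in (iii), and let $N$ be the pull-back of $\kappa/(2\chi^2)$ to $Y$. Since $U$ is finite over $M_{g,r}$, the class $N$ is big on every subvariety meeting $U$. By (ii), there is a homomorphism
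\[f_*(\omega\otimes\Lambda)\longrightarrow\Omega^1_{Y/\Q}(\log D),\]
which is an isomorphism over $U$. Hence, if the image of $j:B\to Y_\C$ meets $U$, every invertible quotient of $j^*\Omega^1_{Y/\Q}(\log D)$ receives a non-zero homomorphism from $j^*f_*(\omega\otimes\Lambda)$. By Lemma \ref{lem:slope}, the hypotheses of Theorem \ref{thm:general} are satisfied.

Choose a model $(\mathscr Y,\mathscr D)$ over a ring $\Z[1/M]$ such that $\mathscr U=\mathscr Y\setminus\mathscr D$ is finite \'etale over $\mathcal M_{g,r}\otimes\Z[1/M]$, say of degree $e$. The pointed curve $(X,\boldsymbol x)$ defines a morphism $\Spec L\to\mathcal M_{g,r}$. Let $\Spec L'$ be a component of its fibre product with $U$, and $P\in U(L')$ be the resulting point. Then $[L':L]\leqslant e$ and $P\notin U(\Qa)$.

Let $w$ be a place of good reduction such that $|M|_w=1$. The scheme $\Spec\OO_w\times_{\mathcal M_{g,r}}\mathscr U$ is finite \'etale over $\OO_w$. Consequently, above $w$, the different of $L'/L$ is trivial and $P$ avoids $D$. The other places of $L$ have total weight at most $\cond_L(X,\boldsymbol x)+\ln M$. Lemma \ref{lem:CW} gives
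\[N^{(1)}_{D,L'}(P)+d(L')\leqslant\cond_L(X,\boldsymbol x)+d(L)+\ln(M\,e!).\]
Since $h_\kappa(X,\boldsymbol x)=2\chi^2h_N(P)+O(1)$, the assertion follows from Theorem \ref{thm:general}.
\end{proof}

\section{Points on a fixed curve}\label{sec:curve}

In this section, we keep the notation of Theorem B (2), and we set $\Lambda=K_X+D$ and $R=N^{(1)}_{D,L}(P)+d(L)$. Since $\Lambda$ is ample, Theorem \ref{thm:taut} has the following consequence. If $h_{\OO_E(1)}(P')\geqslant t\,h_\Lambda(P)-C$ on a set of points, for some $t>0$, then on this set
\begin{equation}\label{eq:absorb}
h_\Lambda(P)\leqslant(t^{-1}+\varepsilon)R+C.
\end{equation}

\begin{proof}[Proof of Theorem B (2.a)]
Let $E$ be the pull-back of $\Omega^1_{X_0}(\log D_0)$, with its natural map to $\Omega^1_{X/K'}(\log D)$. Then $\PP(E)=X$ and $\OO_E(1)=\Lambda$. If $P\notin X_0(\Qa)$, the form $\theta_P$ is non-zero for some index $i$. Thus \eqref{eq:absorb} holds with $t=1$.
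\end{proof}

\begin{proof}[Proof of Theorem B (2.b)]
\textbf{Step 1.} For each index $i$, the bundle $E=\Omega^1_{X/K'}(\log D)$ is an extension
\[0\longrightarrow\OO_X\cdot\mathrm dT_i/T_i\longrightarrow E\longrightarrow\Lambda\longrightarrow0,\]
whose class is the image of $\partial_i$ by the Kodaira--Spencer map. If all these classes vanished, the coordinates of the moduli point of $(X,D)$ in an \'etale chart would be annihilated by every $\partial_i$, and hence would be algebraic. We can therefore fix $i$ such that the extension does not split. Note that $\theta_P(\mathrm dT_i/T_i)=1$, so that $P'$ is defined for every $P$.

A line subbundle of $E_{\Ka}$ is either equal to $\OO_X\cdot\mathrm dT_i/T_i$ or maps injectively to $\Lambda$. In the second case the map is not an isomorphism, since the extension does not split. Thus every line subbundle has degree at most $\chi-1$, and the minimal slope $\mu$ of $E$ satisfies $\mu\geqslant\min\{\chi/2,1\}$. In characteristic zero, $\OO_E(1)-t\Lambda$ is ample for every rational $t<\mu/\chi$ (see \cite[\S6.4]{Laz}). Hence \eqref{eq:absorb} holds for all $P$ and all such positive $t$. This proves the inequality with $c=\max\{2,\chi\}$. If $E$ is semistable, it also proves it with $c=2$ for all $P$, and $\varphi$ can be chosen arbitrarily.

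\textbf{Step 2.} Assume that $E$ is unstable, and let $M$ be its destabilizing subbundle. The composition $M\to E\to\OO_E(1)$ is a section of $\OO_E(1)\otimes M^{-1}$, which vanishes at $P'$ if and only if $\theta_P(P^*M)=0$. Since $\deg(M)>\chi/2$, at the other points one has
\[h_{\OO_E(1)}(P')\geqslant h_M(P)-C\geqslant\tfrac12h_\Lambda(P)-C,\]
and the inequality holds with $c=2$.

It remains to describe the points such that $\theta_P(P^*M)=0$. Let $k$ be the algebraic closure of $K'$ in $\Ka$. The curve $X_{kK_1}$ is the generic fibre of a fibration of a smooth projective surface over $k$, and $M$ defines a foliation of this surface. A point $P$ determines a horizontal curve, and the condition $\theta_P(P^*M)=0$ means that this curve is invariant. Each horizontal curve corresponds to finitely many points of $X(\Ka)$.

By Jouanolou's theorem \cite{Jou}, a foliation of a projective surface in characteristic zero has either finitely many invariant curves or a non-constant rational first integral $\varphi$. In the second case, all but finitely many invariant curves are contained in fibres of $\varphi$, so the corresponding points satisfy $\varphi(P)\in k\cup\{\infty\}$. Moreover, $\varphi$ is not constant on $X$, because $M\neq\OO_X\cdot\mathrm dT_i/T_i$. In both cases, the finitely many remaining points are absorbed by the constant $C$, since $R\geqslant0$.
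\end{proof}

The uniformity in $L$ gives a statement over infinite extensions.

\begin{coro}
Let $X$ be a smooth, projective and geometrically connected curve of genus at least $2$ over $K_1$, such that $X_{\Ka}$ cannot be defined over $\Qa$. Let $K_\infty$ be an algebraic extension of $K_1$ on whose finite subextensions the function $d$ is bounded. Then $X(K_\infty)$ is a set of bounded height.
\end{coro}

\begin{proof}
Apply Theorem B (2.b) with $D=0$.
\end{proof}

\end{document}
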